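\documentclass[12pt]{amsart}
\usepackage{amssymb}
\begin{document}

\def\tit#1{\par\medskip\noindent{\bf #1}\par\smallskip\noindent}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\HH{\mathcal H}
\def\F{\mathcal F}
\def\e{\varepsilon}
\def\s{\sigma}
\def\f{\varphi}
\def\la{\lambda}
\def\dv{\operatorname{div}}
\def\dist{\operatorname{dist}}

\title[Dimension-free estimates in nonhomogeneous spaces]
{Dimension-free weak type estimates in nonhomogeneous spaces and
semiadditivity of Lipschitz harmonic capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We develop the nonhomogeneous Calder\'on-Zygmund theory for the gradient
of the Newtonian kernel in $\R^d$ with constants independent of $d$.
We prove that Lipschitz harmonic capacity is countably semiadditive
with constant $29$ for all $d\ge3$. We also prove a dimension-free $T1$
theorem and a dimension-free weak type $(1,1)$ estimate with respect to
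arbitrary measures. The case of a hyperplane in the last estimate is
Stein's problem on Riesz transforms. For the maximal singular operator
we obtain the weak type with constant $O(\log d)$ from an inequality of
Cotlar type. The proofs use no cubes and no covering lemmas.
\end{abstract}

\maketitle

Let $d\ge3$, let $\s$ be the area of the unit sphere in $\R^d$, and let
$$
\Phi(x):=\frac{|x|^{2-d}}{(d-2)\s},\qquad
K(x):=\nabla\Phi(x)=-\frac{x}{\s|x|^d}.
$$
For a finite measure $\nu$ put $U\nu:=\Phi*\nu$, $T\nu:=K*\nu$ and
$$
T_r\nu(x):=\int_{|x-y|>r}K(x-y)\,d\nu(y).
$$
Thus $-\Delta U\nu=\nu$, and $T$ is the Riesz transform of codimension one.

The Lipschitz harmonic capacity $\kappa(E)$ of a compact set $E$ is the
supremum of the limits $\lim_{x\to\infty}u(x)/\Phi(x)$ over the real
$1$-Lipschitz functions $u$ on $\R^d$ that are harmonic outside $E$ and
vanish at infinity. For other sets one takes the supremum over compact
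subsets.

\tit{Theorem 1.}
For every $d\ge3$ and any Borel sets $E_j\subset\R^d$,
$$
\kappa\Bigl(\bigcup_{j=1}^\infty E_j\Bigr)\le 29\sum_{j=1}^\infty\kappa(E_j).
$$
Moreover, for any finite signed measure $\nu$ and any $r,t>0$,
$$
\kappa\{|T_r\nu|>t\}\le\frac{22\|\nu\|}{t}.
$$
\medskip

The capacity $\kappa$ was introduced by Paramonov [P] as a counterpart of
analytic capacity. The semiadditivity of analytic capacity, asked for by
Vitushkin, was proved by Tolsa [T2]. That of $\kappa$ was proved by
Volberg [V], with a constant depending on $d$. Both proofs rest on
nonhomogeneous $Tb$ theorems, which grew out of the $T1$ theorems of
[NTV1], [T1], and on the weak type estimates of Nazarov, Treil and
Volberg [NTV2]. The best constant for analytic capacity is the subject of
the recent preprint [S], whose methods belong to the plane.

Stein [St2] asked whether the weak type $(1,1)$ constant of the classical
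Riesz transforms is bounded independently of the dimension. This was
recently proved by Ouyang, Spector and Stockdale [OSS]. In our notation
their theorem concerns the area measure on a hyperplane. Theorem 2 below
extends it to all the measures allowed in [NTV2], and Theorems 3 and 4
deal with maximal operators. For a fixed $d$ and with unspecified
constants, Theorems 1, 2 and 4 follow from the works just cited. The new
assertion is the uniformity in $d$, and we use none of those results.

The letter $A$ stands for absolute constants. Vectors and matrices carry
the Euclidean (Hilbert-Schmidt) norm. A scalar or vector measure is called
{\it tame} if it has a bounded compactly supported density. For a
positive tame $\mu$ we write $T_\mu f:=T(f\mu)$, and we denote by $N(\mu)$
the norm of $T_\mu:L^2(\mu)\to L^2(\mu;\R^d)$. This norm is finite, and
$N(\mu')\le cN(\mu)$ whenever $0\le\mu'\le c\mu$. The adjoint operator is
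$g\mapsto-\dv U(g\mu)$.

\tit{Proof.}
We begin by passing to positive measures. For this we use the classical
fact that the obstacle problem preserves the Lipschitz constant of the
obstacle (compare [CK]).

\tit{Majorant Lemma:}
If $E$ is compact and $0<m<\kappa(E)$, then there is a positive measure
$\mu$ on $E$ such that $\|\mu\|\ge m$ and $U\mu$ is $1$-Lipschitz.

\tit{Proof of Majorant Lemma:}
Take $u$ as in the definition of $\kappa(E)$ with $\lim u/\Phi\ge m$. Let
$v_0$ be the infimum of all continuous superharmonic functions $v\ge u$.
Each of them is nonnegative by the minimum principle, and
$C\min(1,\Phi)$ is one of them if $C$ is large. If $v$ is such a
function, then so is $v(\cdot+h)+|h|$. Hence $v_0$ is $1$-Lipschitz. It
inherits the mean value inequality, so it is superharmonic.

If a closed ball misses $E$, the Poisson modification of $v_0$ in this
ball still majorizes $u$, and so it equals $v_0$. Thus $v_0$ is harmonic
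outside $E$. Since $0\le v_0\le C\Phi$, the Riesz decomposition gives
$v_0=U\mu$ with $\mu\ge0$ supported on $E$. Finally,
$\|\mu\|=\lim v_0/\Phi\ge m$.
\medskip

The next lemma replaces the Calder\'on-Zygmund decomposition. It is a
vector version of partial balayage [GS]. The idea of deriving a
dimension-free weak type estimate from such an obstacle problem is due
to [OSS].

\tit{Sweeping Lemma:}
Let $\mu\ge0$ be tame, let $\nu$ be tame with values in $\R$ or $\R^d$, and
let $\tau>0$. There is a function $g$ with $|g|\le\tau$ and
$\int|g|\,d\mu\le\|\nu\|$ such that $W:=U(\nu-g\mu)$ satisfies
$$
\mu\{W\ne0\}\le\frac{\|\nu\|}{\tau},\qquad
\nabla W=0\quad\text{a.e. on }\{W=0\}.
$$
If $\nu\ge0$, then $g\ge0$, and $W\ge0$ everywhere.

\tit{Proof of Sweeping Lemma:}
Let $g$ minimize the continuous convex functional
$\int|\nabla U(\nu-g\mu)|^2dx$ over the set $\{|g|\le\tau\}\subset L^2(\mu)$.
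Then $\int W\cdot(g'-g)\,d\mu\le0$ whenever $|g'|\le\tau$. So
$g=\tau W/|W|$ $\mu$-a.e. on $\Omega:=\{W\ne0\}$. The function $W$ is
$C^1$, has second derivatives in $L^2$, and vanishes at infinity. Hence
$\nabla W=0$ and $\Delta W=0$ a.e. outside $\Omega$. The latter means that
$g\mu=\nu$ there.

Let $\chi:[0,\infty)\to[0,1]$ be smooth, nondecreasing and zero near $0$.
The function $Y=\chi(|W|)W/|W|$ has compact support, and
$$
\nabla W:\nabla Y=\chi'(|W|)\bigl|\nabla|W|\bigr|^2+
\frac{\chi(|W|)}{|W|}\Bigl(|\nabla W|^2-\bigl|\nabla|W|\bigr|^2\Bigr)\ge0 .
$$
Therefore $\int Y\cdot d(\nu-g\mu)\ge0$. Letting $\chi$ increase to $1$ on
$(0,\infty)$, we get $\tau\mu(\Omega)\le|\nu|(\Omega)$. This gives the
bounds for $\mu(\Omega)$ and for $\int|g|\,d\mu$.

If $\nu\ge0$, then $W$ is superharmonic on $\{W<0\}$, so this set is empty
by the minimum principle. Then $g=\tau$ on $\Omega$ and $g\mu=\nu\ge0$
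outside $\Omega$. The lemma is proved.
\medskip

For scalar $\nu$ we have $T\nu=T_\mu g$ a.e. outside $\Omega$, and
$\int|g|^2d\mu\le\tau\|\nu\|$. Hence
$$
\mu\{|T\nu|>t\}\le\frac{\|\nu\|}{\tau}+\frac{N(\mu)^2\tau\|\nu\|}{t^2}.
$$
The same holds for $\dv U\nu$ when $\nu$ is a vector measure. If
$N(\mu)\le N$, the choice $\tau=t/N$ gives, for tame scalar and vector
$\nu$ respectively,
\begin{equation}\label{weak}
\mu\{|T\nu|>t\}\le\frac{2N\|\nu\|}t,\qquad
\mu\{|\dv U\nu|>t\}\le\frac{2N\|\nu\|}t .
\end{equation}
We also need a dual statement. We obtain it by the separation argument of
Uy [U] and Davie and {\O}ksendal [DO].

\tit{Trimming Lemma:}
If $\mu\ge0$ is tame and $0<\e<1$, then there is a measure $\la$ with
$$
0\le\la\le\mu,\qquad \|\la\|\ge(1-\e)\|\mu\|,\qquad
\sup_{\R^d}|T\la|\le \e^{-1/2}N(\mu).
$$

\tit{Proof of Trimming Lemma:}
Let $\mu\ne0$. Consider the fields $T\la$ for all $\la$ with the first two
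properties. They are equicontinuous and decay uniformly, and they form a
compact convex subset of $C_0(\R^d;\R^d)$. Suppose that the lemma fails.
Then there is a vector measure $\nu$ with $\|\nu\|\le1$ and
$$
\inf_\la\int T\la\cdot d\nu>\e^{-1/2}N(\mu).
$$
By compactness we may truncate and mollify $\nu$, and so assume that it is
tame. Apply Sweeping Lemma with $1/\tau=\e\|\mu\|$, and let $h$ be the
indicator of $\{W=0\}$. Then $\la=h\mu$ has the first two properties, and
$\int T\la\cdot d(\nu-g\mu)=-\int\dv W\,d\la=0$. So
$$
\int T\la\cdot d\nu=\int T_\mu h\cdot g\,d\mu\le
N(\mu)\|\mu\|^{1/2}\tau^{1/2}=\e^{-1/2}N(\mu),
$$
a contradiction.
\medskip

The main step is a $T1$ theorem with an absolute constant.

\tit{Key Lemma:}
If $\mu\ge0$ is tame and $|T\mu|\le1$ on $\R^d$, then $N(\mu)\le11$.
\medskip

Let us finish the proof of Theorem 1 before proving this. Say that a
finite positive measure $\mu$ is {\it of class} $N$ if it is a weak limit
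of positive tame measures $\mu_n$ with $N(\mu_n)\le N$. If $\mu$ has
compact support and $U\mu$ is $1$-Lipschitz, then $\mu$ is of class $11$,
since Key Lemma applies to its mollifications. We claim that every $\mu$
of class $N$ satisfies
\begin{equation}\label{class}
\mu(F)\le\frac{3\sqrt3}2N\kappa(F),\qquad
\mu\{|T_r\nu|>t\}\le\frac{2N\|\nu\|}t
\end{equation}
for all Borel sets $F$ and all finite signed measures $\nu$. We shall use
that $\mu(O)\le\liminf\mu_n(O)$ for open sets $O$.

In the first inequality we may take $F$ compact. Let $O_k$ be its open
$\frac1k$-neighborhood, and choose $n_k$ with
$\mu_{n_k}(O_k)\ge\mu(F)-\frac1k$. Apply Trimming Lemma with $\e=\frac13$
to the restriction of $\mu_{n_k}$ to $O_k$. A weak limit point $\la$ of the
resulting measures is supported on $F$, has mass at least
$\frac23\mu(F)$, and satisfies $|\nabla U\la|\le\sqrt3N$ in the sense of
distributions. Hence $\|\la\|\le\sqrt3N\kappa(F)$, as required.

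For tame $\nu$ the sets in \eqref{weak} are open, so \eqref{weak} holds
for every $\mu$ of class $N$. For general $\nu$, take bounded radial
probability densities $\f_n$ supported in $\{r\le|x|\le r+\frac1n\}$. By
Newton's theorem, every radial probability density $\f$ satisfies
\begin{equation}\label{newton}
K*\f(x)=K(x)\int_{|y|<|x|}\f(y)\,dy .
\end{equation}
So the tame measures $\nu_n=(\nu|_{B(0,n)})*\f_n$ satisfy
$T\nu_n\to T_r\nu$ at every point. Fatou's lemma completes the proof of
\eqref{class}.

Now let $E\subset\bigcup E_j$ be compact, and let $m$ and $\mu$ be as in
Majorant Lemma. Since $\frac{3\sqrt3}2\cdot11<29$,
$$
m\le\sum_j\mu(E_j)\le29\sum_j\kappa(E_j).
$$
If instead $E\subset\{|T_r\nu|>t\}$, then $m\le22\|\nu\|/t$. This gives
Theorem 1. In the same way, both inequalities \eqref{weak} hold with
$\kappa$ in place of $\mu$ and with $N=11$.

\tit{Proof of Key Lemma.}
We split $T_\mu$ into paraproducts and parts that act on a Sobolev space.
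This scheme goes back to David and Journ\'e [DJ] and Lemari\'e [L]. Here
the Sobolev estimates come from two exact identities, and the
Littlewood-Paley decomposition comes from a Markov semigroup generated
by $\mu$ itself.

Put $u=U\mu$ and $b=\nabla u$, so that $|b|\le1$. We write
$\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the scalar product and the
norm of $L^2(\mu)$, and $\|\cdot\|_2$ for the norm of $L^2(dx)$. Let
$$
\HH=\{F\in L^{2d/(d-2)}(dx):\nabla F\in L^2(dx)\},
$$
with the norm $\|\nabla F\|_2$. Then $C_c^\infty$ is dense in $\HH$, and
$\HH$ maps continuously into $L^2(\mu)$. For $f\in L^2(\mu)$ the function
$Gf:=U(f\mu)$ lies in $\HH$, and
\begin{equation}\label{green}
\int\nabla Gf\cdot\nabla F\,dx=\langle f,F\rangle,\qquad F\in\HH .
\end{equation}
As an operator on $L^2(\mu)$, $G$ is therefore bounded, self-adjoint,
positive and injective. Put $\Lambda=G^{-1}$ and
$$
\|f\|_-:=\langle Gf,f\rangle^{1/2}=\|\nabla Gf\|_2 .
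$$
These operators act on vector functions componentwise.

\smallskip
1) {\it Two commutator estimates.} For scalar $F\in\HH$, $f\in L^2(\mu)$
and $\R^d$-valued $Y\in\HH$, $g\in L^2(\mu)$ we claim that
\begin{align}
|\langle T_\mu F-bF,g\rangle|&\le\|\nabla F\|_2\,\|g\|_-,\label{c1}\\
|\langle T_\mu f+bf,Y\rangle|&\le3\|f\|_-\,\|\nabla Y\|_2 .\label{c2}
\end{align}
We may take $F,Y\in C_c^\infty$. The field $X=\nabla U(F\mu)-F\nabla u$
belongs to $\HH$. The terms containing $\mu$ cancel in its divergence:
$$
\dv X=-\nabla F\cdot\nabla u,\qquad
\partial_iX_j-\partial_jX_i=\partial_jF\,\partial_iu-\partial_iF\,\partial_ju .
$$
By the Plancherel theorem and the Lagrange identity,
$$
\|\nabla X\|_2^2=\|\dv X\|_2^2+\sum_{i<j}\|\partial_iX_j-\partial_jX_i\|_2^2
=\int|\nabla F|^2|\nabla u|^2dx\le\|\nabla F\|_2^2 .
$$
Together with \eqref{green} this gives \eqref{c1}.

For \eqref{c2}, put $w=Gf$ and consider the tensor from the Rellich
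identity,
$$
\Theta=\nabla u\otimes\nabla w+\nabla w\otimes\nabla u-(\nabla u\cdot\nabla w)I .
$$
Both $u$ and $w$ have second derivatives in $L^2$, and
$$
\dv\Theta=\Delta u\,\nabla w+\Delta w\,\nabla u=-(T_\mu f+bf)\mu .
$$
So the left side of \eqref{c2} equals
$$
\Bigl|\int\Theta:\nabla Y\,dx\Bigr|\le
\|\nabla w\|_2\bigl(2\|\nabla Y\|_2+\|\dv Y\|_2\bigr).
$$
By Plancherel, $\|\dv Y\|_2\le\|\nabla Y\|_2$, and \eqref{c2} follows.

\smallskip
2) {\it The semigroup.} Let $0\le f\le1$ and $w=(I+\e\Lambda)^{-1}f$. Then
$w=Gh$ with $\e h=f-w$, and we may regard $w$ as an element of $\HH$. By
\eqref{green},
$$
\e\|\nabla(w-1)^+\|_2^2=\langle f-w,(w-1)^+\rangle\le0,\qquad
\e\|\nabla w^-\|_2^2=-\langle f-w,w^-\rangle\le0 .
$$
Hence $0\le w\le1$. It follows that
$e^{-\e\Lambda}=\lim_n(I+\frac\e n\Lambda)^{-n}$ also preserves the set
$\{0\le f\le1\}$.

Fix $\e>0$. For $k\ge0$ put
$$
P=e^{-\e\Lambda},\qquad t_k=2^{k+1}\e,\qquad
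S_k=P^{2^{k+1}}=e^{-t_k\Lambda},\qquad D_k=S_k-S_{k+1}.
$$
If $s_k=2^ks_0>0$, then
$$
\sum_k\frac{(e^{-s_k}-e^{-2s_k})^2}{s_k}\le\sum_ks_ke^{-2s_k}
\le2\int_0^\infty e^{-2s}ds=1 .
$$
We regard $S_kf=G(\Lambda S_kf)$ as an element of $\HH$, so that
$\|\nabla S_kf\|_2^2=\langle\Lambda S_kf,S_kf\rangle$. By the spectral
theorem, each of the three sums
\begin{equation}\label{sq}
\sum_kt_k\|\nabla S_kf\|_2^2,\qquad \sum_kt_k^{-1}\|D_kf\|_-^2,\qquad
\sum_k\|D_kf\|^2
\end{equation}
is at most $\|f\|^2$.

\smallskip
3) {\it The paraproducts.} In the next statement one of the functions
$f,g$ is scalar and the other is $\R^d$-valued. The two vectors in a
product are multiplied scalarly.

\tit{Sublemma.}
For every $m\ge1$,
$$
\Bigl|\sum_{k<m}\int (S_{k+1}f)\,b\,(D_kg)\,d\mu\Bigr|\le3\|f\|\,\|g\| .
$$

\tit{Proof.}
We use Rota's martingale dilation [R], as in [St1]. Only the symmetry of
$P$, its invariant set $\{0\le f\le1\}$ and the bound $|b|\le1$ matter
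here, so we may normalize $\mu$ to have mass $1$.

The operator $P$ is given by a kernel $p(x,dy)\ge0$ of mass at most $1$,
symmetric with respect to $\mu$. Define a Markov chain on
$\R^d\times\{\pm1\}$ as follows. It moves according to $p$ and keeps the
sign; with the remaining probability it stays at $x$ and chooses a new
sign at random. This chain is reversible for the product of $\mu$ and the
uniform distribution of signs. Let $X_0,X_1,\dots$ be its stationary
version. Extend $f$ and $g$ as odd functions of the sign, and $b$ as an
even one. On odd functions the transition operator acts as $P$.

Let $\F_k$ be generated by the $X_n$ with $n\ge2^k$. Let $f_k,g_k,b_k$ be
the conditional expectations of $f(X_0),g(X_0),b(X_0)$ with respect to
$\F_k$. These are reverse martingales. By reversibility
$f_k=(P^{2^k}f)(X_{2^k})$, and so $\E[f_k|X_0]=S_kf(X_0)$. The same holds
for $g$. In particular,
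$$
\sum_k\E|f_k-S_kf(X_0)|^2=
\sum_k\bigl(\|P^{2^k}f\|^2-\|P^{2^{k+1}}f\|^2\bigr)\le\|f\|^2 .
$$
Also $\sum_k\E|g_k-g_{k+1}|^2\le\|g\|^2$. The sum to be estimated equals
$$
\sum_{k<m}\E\bigl[S_{k+1}f(X_0)\,b(X_0)\,(g_k-g_{k+1})\bigr].
$$
Replacing $S_{k+1}f(X_0)$ by $f_{k+1}$ changes it by at most $\|f\|\|g\|$.
After this replacement and conditioning it becomes
$$
\sum_{k<m}\E\bigl[f_{k+1}(b_k-b_{k+1})(g_k-g_{k+1})\bigr].
$$
Put $M_j=\max_{j\le i\le m}|f_i|^2$ and $M_{m+1}=0$. Then $M_j-M_{j+1}$ is
nonnegative and $\F_j$-measurable, while
$\E\bigl[\sum_{k<j}|b_k-b_{k+1}|^2\big|\F_j\bigr]\le1$. By Doob's
inequality,
\begin{align*}
\sum_{k<m}\E|f_{k+1}|^2|b_k-b_{k+1}|^2
&\le\sum_{j=1}^m\E\Bigl[(M_j-M_{j+1})\sum_{k<j}|b_k-b_{k+1}|^2\Bigr]\\
&\le\E M_1\le4\|f\|^2 .
\end{align*}
So the modified sum is at most $2\|f\|\|g\|$ in absolute value, and
Sublemma is proved.

\medskip
4) {\it Summation.} Let $f$ be scalar and $g$ be $\R^d$-valued, with
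$\|f\|=\|g\|=1$. By telescoping,
$$
\langle T_\mu S_0f,S_0g\rangle-\langle T_\mu S_mf,S_mg\rangle=
\sum_{k<m}\bigl(\langle T_\mu S_kf,D_kg\rangle+
\langle T_\mu D_kf,S_{k+1}g\rangle\bigr).
$$
The $k$th term on the right is
\begin{multline*}
\langle(T_\mu-b)S_kf,D_kg\rangle+\langle(T_\mu+b)D_kf,S_{k+1}g\rangle
+\langle bD_kf,D_kg\rangle\\
+\langle bS_{k+1}f,D_kg\rangle-\langle bD_kf,S_{k+1}g\rangle .
\end{multline*}
By \eqref{c1}, \eqref{c2}, \eqref{sq} and the Cauchy-Schwarz inequality,
the first three expressions contribute at most $1$, $3$ and $1$ to the
sum. By Sublemma, each of the last two contributes at most $3$. The total
is $11$. Now $T_\mu$ is bounded, $S_m\to0$ as $m\to\infty$, and $S_0\to I$
strongly as $\e\to0$. Hence $|\langle T_\mu f,g\rangle|\le11$. This proves
Key Lemma, and with it Theorem 1.
\medskip

We turn to an arbitrary positive Radon measure $\mu$. Let $\|T\|_\mu$ be
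the supremum over $r>0$ of the norms of the operators
$f\mapsto T_r(f\mu)$ from $L^2(\mu)$ to $L^2(\mu;\R^d)$. Let $[\mu]$ be the
least $c$ such that $\mu(F)\le c\,\kappa(F)$ for all compact $F$. We
normalize the Ahlfors condition so that the area on a hyperplane
satisfies it:
\begin{equation}\label{ahl}
\mu(B(x,r))\le\omega r^{d-1}\qquad\text{for all }x\in\R^d,\ r>0,
\end{equation}
where $\omega$ is the volume of the unit ball of $\R^{d-1}$.

\tit{Theorem 2.}
(a) For every $\mu$ we have $\|T\|_\mu\le A[\mu]$ and
$\mu\{|T_r\nu|>t\}\le22[\mu]\|\nu\|/t$.

\noindent
(b) If $\mu$ has compact support and $U\mu$ is $1$-Lipschitz, then
$[\mu]\le29$.

\noindent
(c) If $\mu$ satisfies \eqref{ahl}, then $[\mu]\le3(\|T\|_\mu+1)$, and for
any finite signed measure $\nu$ and any $r,t>0$,
$$
\mu\{|T_r\nu|>t\}\le\frac{2(\|T\|_\mu+1)\|\nu\|}{t}.
$$
\medskip

Part (c) is the weak type theorem of [NTV2] for the kernel $K$, freed of
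the dimension. Part (b) cannot be reduced to (c). The area measure on the
unit sphere has a $1$-Lipschitz potential, but it violates \eqref{ahl} by
the factor $\s/\omega\sim\sqrt{2\pi d}$.

\tit{Proof.}
Part (b) is contained in \eqref{class}, and the weak type estimate in (a)
follows from Theorem 1. For the rest we may assume that $\mu$ has compact
support.

Let $[\mu]=1$. Take bounded radial probability densities $\f,\psi$ with
compact support, and put $\mu'=\mu*\f+\mu*\psi$. This measure is tame, and
$[\mu']\le2$ because $\kappa$ is translation invariant. By the capacitary
form of \eqref{weak}, both $T_{\mu'}$ and its adjoint are of weak type
$(1,1)$ with constant $44$. The Marcinkiewicz theorem holds for Hilbert
space valued functions with absolute constants. So both operators have
norm at most $AN(\mu')^{1/2}$ in $L^{4/3}(\mu')$. By duality, $T_{\mu'}$ has
the same bound in $L^4(\mu')$. Interpolating again, we get
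$N(\mu')\le AN(\mu')^{1/2}$, and thus $N(\mu')\le A$.

By the Cauchy-Schwarz inequality, $(f\mu)*\f=f'\mu'$ with
$\|f'\|_{L^2(\mu')}\le\|f\|_{L^2(\mu)}$, and similarly for $(g\mu)*\psi$.
Hence the kernel $K*\f*\psi$ defines an operator of norm at most $A$ in
$L^2(\mu)$. Shrink the support of $\psi$ to the origin. Then take the
densities $\f=\f_n$ used above and apply \eqref{newton}. This proves (a).

In (c) put $N=\|T\|_\mu$, which we may assume finite. Let
$p_s(x)=(4\pi s)^{-d/2}e^{-|x|^2/4s}$ and $\mu_s=p_s*\mu$. By \eqref{ahl},
the $\mu$-integral of a radially decreasing function is at most its
integral over a hyperplane through the center. Therefore
\begin{equation}\label{heat}
p_s*\mu\le M:=(4\pi s)^{-1/2}\qquad\text{everywhere.}
\end{equation}
The Gaussian Poincar\'e inequality
$p_s*|\Psi|^2\le|p_s*\Psi|^2+2s\,p_s*|\nabla\Psi|^2$ now gives
\begin{equation}\label{poin}
\int|\Psi|^2d\mu_s\le\int|p_s*\Psi|^2d\mu+2sM\|\nabla\Psi\|_2^2 .
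\end{equation}

First take $\Psi=Bg:=\dv U(p_s*(g\mu))$ with $g\in L^2(\mu;\R^d)$. Then
$$
\|\nabla\Psi\|_2^2\le\|p_s*(g\mu)\|_2^2\le M\|g\|^2_{L^2(\mu)} .
$$
By \eqref{newton}, the kernel $K*p_{2s}$ is an average of truncations of
$K$. So $\|p_s*\Psi\|_{L^2(\mu)}\le N\|g\|_{L^2(\mu)}$. Thus the operator
$B:L^2(\mu;\R^d)\to L^2(\mu_s)$ satisfies
$\|B\|^2\le N^2+2sM^2=N^2+\frac1{2\pi}$.

Next take $\Psi=T(f\mu_s)$, with $f$ bounded and compactly supported. Then
$p_s*\Psi=-B^*f$ and
$\|\nabla\Psi\|_2^2=\|f\mu_s\|_2^2\le M\|f\|_{L^2(\mu_s)}^2$. By
\eqref{poin},
$$
\|T(f\mu_s)\|_{L^2(\mu_s)}^2\le\bigl(N^2+\tfrac1\pi\bigr)\|f\|^2_{L^2(\mu_s)} .
$$
The restrictions of $\mu_s$ to $B(0,1/s)$ are tame and tend to $\mu$ as
$s\to0$. So $\mu$ is of class $N+1$, and (c) follows from \eqref{class}.
Note for later use that these approximating measures also satisfy
\eqref{ahl}.

\tit{Corollary.}
If $\mu$ is the area measure on the boundary of a convex body
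$Q\subset\R^d$, then $[\mu]\le58$. Hence the truncated Riesz transforms on
$\partial Q$ are bounded in $L^2$ and of weak type $(1,1)$ with constants
independent of $Q$ and $d$.

\tit{Proof.}
After a translation and a dilation, $0\in Q\subset B(0,\frac12)$. The
function $\min(-\dist(x,Q),\,2-2|x|)$ is concave and $2$-Lipschitz. It
equals $-\dist(x,Q)$ for $|x|\le1$ and $2-2|x|$ for $|x|\ge2$. For
$|x|\ge3$ replace it by $c_1+c_2\Phi$, matching the values and the
derivatives on $|x|=3$. The result is $c_1+U\la$, where $\la\ge0$ has
compact support and $U\la$ is $2$-Lipschitz. In the unit ball
$\la=\Delta\dist(\cdot,Q)\ge\mu$. This inequality is clear for smooth $Q$
and follows in general by approximation. Now apply Theorem 2.
\medskip

The weak type estimate can be strengthened to a statement about the
potential itself. For a finite measure $\nu\ge0$ define the maximal slope
$$
L\nu(x):=\sup\Bigl\{\frac{U\nu(x)-U\nu(y)}{|x-y|}:\ y\ne x,\ U\nu(y)<\infty\Bigr\}.
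$$
We have $L\nu(x)\le t$ exactly when $U\nu$ agrees at $x$ with its largest
$t$-Lipschitz minorant.

\tit{Theorem 3.}
For any finite measure $\nu\ge0$ and any $t>0$,
$$
\kappa\{L\nu>t\}\le\frac{88\|\nu\|}t .
$$

\tit{Proof.}
Let first $\mu,\nu\ge0$ be tame, and let $\tau>0$. We claim that there is a
measure $\la$ such that
\begin{equation}\label{dec}
\begin{gathered}
0\le\la\le2\tau\mu,\qquad |T\la|\le4\tau N(\mu),\qquad U\la\le U\nu,\\
\mu\{U\la<U\nu\}\le\frac{2\|\nu\|}\tau .
\end{gathered}
\end{equation}
Put $\nu_0=\nu$ and $\tau_j=2^{-j}\tau$. Given $\nu_j$, apply Sweeping
Lemma at the level $\tau_j$ to get $g_j$ and $W_j\ge0$. Then apply Trimming
Lemma with $\e=\frac14$ to $g_j\mu$ to get $\la_j$, and put
$\nu_{j+1}=g_j\mu-\la_j$. We have
$$
U\nu_j=W_j+U\la_j+U\nu_{j+1},\qquad |T\la_j|\le2\tau_jN(\mu),\qquad
\|\nu_j\|\le4^{-j}\|\nu\| .
$$
In particular $\mu\{W_j\ne0\}\le2^{-j}\|\nu\|/\tau$. Since
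$0\le\nu_{j+1}\le\tau_j\mu$, the potentials $U\nu_j$ tend to $0$ uniformly.
So $\la=\sum\la_j$ satisfies $U\nu-U\la=\sum W_j$, and \eqref{dec} follows.

Wherever $U\la=U\nu$ we have $L\nu\le4\tau N(\mu)$. Hence, if $N(\mu)\le N$,
$$
\mu\{L\nu>t\}\le\frac{8N\|\nu\|}t .
$$
The set $\{L\nu>t\}$ is open, so this holds for every $\mu$ of class $N$.
For general $\nu$, let $\nu_n$ be the convolution of $\nu|_{B(0,n)}$ with
the normalized indicator of $B(0,\frac1n)$. Then $U\nu_n$ increases to
$U\nu$ everywhere, so $L\nu\le\liminf L\nu_n$, and the estimate persists.
Majorant Lemma and the value $N=11$ finish the proof.
\medskip

Finally we consider the maximal singular operator
$T^\sharp\nu:=\sup_{r>0}|T_r\nu|$. As is pointed out in [GM], the theorem
of [OSS] does not cover it even on a hyperplane. Cotlar's inequality, as
used in [NTV2], requires doubling balls. We replace it by a pointwise
inequality at the points where two potentials touch.

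\tit{Theorem 4.}
(a) Let $\nu,\la\ge0$ be tame, and let $\la/c$ satisfy \eqref{ahl} for some
$c>0$. If $U\la\le U\nu$ everywhere and $U\la(x)=U\nu(x)$, then
$$
T^\sharp\nu(x)\le\sup_{\R^d}|T\la|+c\,(12+6\log d).
$$

\noindent
(b) If $\mu$ satisfies \eqref{ahl}, then for any finite signed measure
$\nu$ and any $t>0$,
$$
\mu\{T^\sharp\nu>t\}\le\frac{A(\|T\|_\mu+\log d)\|\nu\|}t .
$$

\tit{Proof.}
In (a) we may take $x=0$ and $c=1$. By Newton's theorem, $T_r\la(0)$ is
the mean of $T\la$ over the sphere of radius $r$. So it suffices to show,
for each $r>0$ and each unit vector $e$, that
\begin{equation}\label{goal}
e\cdot T_r(\nu-\la)(0)=-\int_{|y|>r}\partial_e\Phi\,d(\nu-\la)\le12+6\log d .
\end{equation}
Put $w=U\nu-U\la$. Then $w\ge0$ and $w(0)=0$. Hence, for every constant
$a$ and every locally integrable potential $U\eta$ with $\eta\ge0$,
\begin{equation}\label{test}
\int(a\Phi-U\eta)\,d(\nu-\la)=aw(0)-\int w\,d\eta\le0 .
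\end{equation}
Recall that a nonnegative superharmonic function vanishing at infinity is
such a potential.

Write $\Phi(\rho)$ for the value of $\Phi$ on the sphere $|y|=\rho$. Apply
\eqref{test} to $(\Phi-\Phi(\rho))^+=\Phi-\min(\Phi,\Phi(\rho))$. Since
$\omega\le\s$,
\begin{equation}\label{rad}
\int(\Phi-\Phi(\rho))^+d\nu\le\int(\Phi-\Phi(\rho))^+d\la=
\int_0^\rho\frac{\la(B(0,s))}{\s s^{d-1}}\,ds\le\rho .
\end{equation}
Taking $2\rho$ in place of $\rho$, we see that
$(\nu+\la)(B(0,\rho))\le8d\s\rho^{d-1}$. Consequently
$\int_{|y|>r}|y|^{-d}d(\nu+\la)\le8d^2\s/r$.

Now put $\e=r/d^3$ and
$$
q(y)=\frac{\Phi(y)-\Phi(y+\e e)}\e,\qquad h(y)=\frac{\Phi(y)-\Phi(r)}r .
$$
For $|y|\ge r$ we have $(|y|-\e)^{-d}\le2|y|^{-d}$, and so
$$
|q(y)|\le\frac2{\s|y|^{d-1}},\qquad
|q(y)+\partial_e\Phi(y)|\le\frac{\e d}{\s|y|^d}.
$$
Thus replacing $-\partial_e\Phi$ by $q$ changes the integral in
\eqref{goal} by at most $8$.

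Let $\psi=\max(q,h)$. The function
$$
\frac{\Phi}\e-\psi=\min\Bigl(\frac{\Phi(\cdot+\e e)}\e,\
\Bigl(\frac1\e-\frac1r\Bigr)\Phi+\frac{\Phi(r)}r\Bigr)
$$
is a potential, so $\int\psi\,d\nu\le\int\psi\,d\la$ by \eqref{test}. We have
$h\ge0$ for $|y|\le r$. For $|y|\ge2r$ we have
$h\le-\Phi(r)/(2r)\le q$, because $2(d-2)\le2^{d-2}$. Therefore
$$
q\,{\bf 1}_{\{|y|>r\}}\le\psi\le
q\,{\bf 1}_{\{|y|>r\}}+|q|\,{\bf 1}_{\{|y|<2r\}}+h^+ .
$$
By \eqref{rad}, $\int h^+d\la\le1$. So
$$
\int_{|y|>r}q\,d(\nu-\la)\le1+\int_{|y|<2r}|q|\,d\la .
$$

It remains to bound the last integral by $3+6\log d$. Since
$\Phi=\int_0^\infty p_s\,ds$, it is at most $\int_0^\infty I(s)\,ds$, where
$$
I(s)=\frac1\e\int_{|y|<2r}|p_s(y)-p_s(y+\e e)|\,d\la(y).
$$
We use \eqref{heat}, applied to $\la$, in three ways.

1) For $s\le\e^2$ we have $I(s)\le\frac2\e(4\pi s)^{-1/2}$. This range
contributes at most $2$.

2) For $\e^2\le s\le r^2$ we use
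\begin{align*}
|\partial_ep_s(y)|=\frac{|y\cdot e|}{2s}p_s(y)
&\le\frac{2e^{-1/4}}{\sqrt s}\cosh\Bigl(\frac{y\cdot e}{2\sqrt s}\Bigr)p_s(y)\\
&=\frac{p_s(y+\sqrt s\,e)+p_s(y-\sqrt s\,e)}{\sqrt s},
\end{align*}
where $e^{-1/4}$ means $\exp(-1/4)$. This gives $I(s)\le1/s$, and the range
contributes at most $6\log d$.

3) For $s\ge r^2$ we use $|\partial_ep_s(y)|\le\frac{3r}{2s}p_s(y)$, valid
for $|y|\le3r$. This gives $I(s)\le\frac{3r}{2s}(4\pi s)^{-1/2}$, and the
range contributes at most $1$.

So \eqref{goal} holds, and (a) is proved.

In (b) we may assume that $\nu\ge0$ and that $\mu$ has compact support. If
both measures are tame, then \eqref{dec} and (a) with $c=2\tau$ give
$$
\mu\bigl\{T^\sharp\nu>\tau(4N(\mu)+24+12\log d)\bigr\}\le\frac{2\|\nu\|}\tau .
$$
For tame $\nu$ the sets $\{T^\sharp\nu>t\}$ are open. So the estimate
passes to general $\mu$, with $\|T\|_\mu+1$ in place of $N(\mu)$, along the
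approximation constructed in the proof of Theorem 2(c).

For general $\nu$ take the measures $\nu_n$ from the end of the proof of
Theorem 3. For each $x$ we have $T_r\nu_n(x)\to T_r\nu(x)$ whenever
$\nu(\partial B(x,r))=0$, that is, for all but countably many $r$. Also
$T_r\nu(x)$ is right continuous in $r$. Hence
$T^\sharp\nu\le\liminf T^\sharp\nu_n$, and Fatou's lemma gives (b).
\medskip

{\bf Remark.} We do not know whether the term $\log d$ in Theorem 4(b)
can be removed for general $\mu$. We make no claim that the numerical
constants are sharp. The method depends on the Laplacian, both through
the identities behind \eqref{c1}, \eqref{c2} and through the maximum
principle. It therefore says nothing about general Calder\'on-Zygmund
kernels or about Riesz transforms of higher codimension.

\tit{References}

[CK] L. Caffarelli, D. Kinderlehrer, Potential methods in variational
inequalities. J. Analyse Math., {\bf 37} (1980), pp. 285-295.

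[DJ] G. David, J.-L. Journ\'e, A boundedness criterion for generalized
Calder\'on-Zygmund operators. Ann. of Math., {\bf 120} (1984),
pp. 371-397.

[DO] A. M. Davie, B. {\O}ksendal, Analytic capacity and differentiability
properties of finely harmonic functions. Acta Math., {\bf 149} (1982),
pp. 127-152.

[GM] C. E. Guti\'errez, J. Manfredi, A direct obstacle proof of a
dimension-free weak-type $(1,1)$ bound for the Gaussian Riesz transforms.
Preprint, 2026, arXiv:2610.26478.

[GS] B. Gustafsson, M. Sakai, Properties of some balayage operators, with
applications to quadrature domains and moving boundary problems.
Nonlinear Anal., {\bf 22} (1994), pp. 1221-1245.

[L] P. G. Lemari\'e, Continuit\'e sur les espaces de Besov des op\'erateurs
d\'efinis par des int\'egrales singuli\`eres. Ann. Inst. Fourier, {\bf 35}
(1985), No. 4, pp. 175-187.

[NTV1] F. Nazarov, S. Treil, A. Volberg, Cauchy integral and
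Calder\'on-Zygmund operators on nonhomogeneous spaces. Internat. Math.
Res. Notices, 1997, No. 15, pp. 703-726.

[NTV2] F. Nazarov, S. Treil, A. Volberg, Weak type estimates and Cotlar
inequalities for Calder\'on-Zygmund operators on nonhomogeneous spaces.
Internat. Math. Res. Notices, 1998, No. 9, pp. 463-487.

[OSS] Y. Ouyang, D. Spector, C. B. Stockdale, A dimension-free weak-type
$(1,1)$ bound for the vector Riesz transform on $\R^n$. Preprint, 2026,
arXiv:2608.18068.

[P] P. V. Paramonov, On harmonic approximation in the $C^1$-norm. Mat.
Sbornik, {\bf 181} (1990), No. 10, pp. 1341-1365.

[R] G.-C. Rota, An ``Alternierende Verfahren'' for general positive
operators. Bull. Amer. Math. Soc., {\bf 68} (1962), pp. 95-102.

[S] Subadditivity of analytic capacity. Preprint, 2026, arXiv:2612.12389.

[St1] E. M. Stein, Topics in harmonic analysis related to the
Littlewood-Paley theory. Ann. of Math. Studies, {\bf 63}, Princeton, 1970.

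[St2] E. M. Stein, Problems in harmonic analysis related to curvature and
oscillatory integrals. Proc. Internat. Congress Math. (Berkeley, 1986),
pp. 196-221.

[T1] X. Tolsa, $L^2$-boundedness of the Cauchy integral operator for
continuous measures. Duke Math. J., {\bf 98} (1999), pp. 269-304.

[T2] X. Tolsa, Painlev\'e's problem and the semiadditivity of analytic
capacity. Acta Math., {\bf 190} (2003), pp. 105-149.

[U] N. X. Uy, Removable sets of analytic functions satisfying a Lipschitz
condition. Ark. Mat., {\bf 17} (1979), pp. 19-27.

[V] A. Volberg, Calder\'on-Zygmund capacities and operators on
nonhomogeneous spaces. CBMS Regional Conf. Ser. in Math., {\bf 100},
Amer. Math. Soc., 2003.

\end{document}
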